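# The non-volume-preserving Zimmer conjecture for all higher-rank semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a lattice in a semisimple Lie group $G$ with finite center whose noncompact simple factors have real rank at least 2. We prove that every $C^{1+\kappa}$ action of $\Gamma$ on a closed manifold of dimension less than that of the smallest flag manifold of $G$ preserves a Riemannian metric. The bound is sharp. The main step is a lower bound for the multiplicity of a restricted root as a Lyapunov functional of the suspended action.

## 1. Introduction

Let $G$ be a connected noncompact semisimple Lie group with finite center, all of whose noncompact simple factors have real rank at least 2. Let $\Gamma<G$ be a lattice, $M$ a closed manifold, and $0<\kappa\le1$. We use the notation of [BFH1]:

- $v(G)$ is the least codimension of a proper parabolic subgroup of $G$.
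- $n(G)$ is the least dimension of a nontrivial real representation of the Lie algebra $\mathfrak g$.
- $d(G)$ is the least dimension of a nontrivial homogeneous space of a compact form of a simple factor of the complexification of $G$.
- $r(G)\le v(G)$ is the minimal resonant codimension. It counts rays of restricted roots and ignores their multiplicities.

The non-volume-preserving Zimmer conjecture [BFH1, Conjecture 1.2(1),(4)] says that an action of $\Gamma$ on $M$ preserves a Riemannian metric if $\dim M<v(G)$, and has finite image if also $\dim M<d(G)$. The actions on flag manifolds $G/Q$ show that $v(G)$ cannot be increased.

### Previous results

Brown, Fisher and Hurtado obtained an invariant metric when $\dim M<r(G)$, and when $\dim M=r(G)$ and a volume is preserved. They did this for cocompact lattices in [BFH1, Theorem 2.1] and for nonuniform lattices in [BFH2, BFH3]. This settles the conjecture for split groups.

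The best results I know for nonsplit groups are due to An, Brown and Zhang [ABZ], extending [Zh]. They prove the conjecture for complex groups, for $EII$, for $\mathrm{SO}^*(2n)$ with $n\ge14$, for $\mathrm{SU}(p,p)$, and in the ranges in the last column below.

| $G$ | $r(G)$ | $v(G)$ | conjecture previously known for |
|---|---|---|---|
| $\mathrm{SO}^+(2,q)$, $q\ge3$ | $3$ | $q$ | $q\le4$ |
| $\mathrm{SO}^+(p,q)$, $3\le p<q$ | $2p-1$ | $p+q-2$ | $q\le(p^2+p+4)/2$ |
| $\mathrm{SU}(p,q)$, $2\le p<q$ | $2p-1$ | $2(p+q)-3$ | $q\le(p^2-p+2)/2$ |
| $\mathrm{Sp}(p,q)$, $2\le p<q$ | $2p-1$ | $4(p+q)-5$ | no $(p,q)$ |
| $\mathrm{SL}(n,\mathbb H)$, $n\ge3$ | $n-1$ | $4n-4$ | $n\ge5$ |

The very recent preprint [PT] also bears on Zimmer's conjectures. I have seen only excerpts of it and cannot compare its results in detail with those below. Nothing from it is used here.

### New results

An action $\alpha$ has *uniform subexponential growth of derivatives* if for every $\varepsilon>0$ there is $C_\varepsilon$ with $\sup_M\|D\alpha(\gamma)\|\le C_\varepsilon e^{\varepsilon|\gamma|}$ for all $\gamma\in\Gamma$. Here $|\gamma|$ is word length.

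**Theorem A.** *Let $G$ and $\Gamma$ be as above, and let $\alpha:\Gamma\to\mathrm{Diff}^{1+\kappa}(M)$ be an action. Suppose that either*

1. *$\dim M<v(G)$, or*
2. *$\dim M=v(G)$ and $\alpha$ preserves a smooth volume.*

*Then $\alpha$ has uniform subexponential growth of derivatives and preserves a continuous Riemannian metric. If $\alpha$ is $C^k$ with $k\ge2$, the metric can be taken $C^{k-1-\delta}$ for all $\delta>0$. If moreover $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.*

Case 1 is the non-volume-preserving conjecture for all $G$ and all lattices, in regularity $C^{1+\kappa}$. I make no claim about volume-preserving actions in the range $v(G)<\dim M<n(G)$.

Theorem A follows from a statement valid in every dimension. Let $X=(G\times M)/\Gamma$ be the suspension, a $G$-space fibering over $G/\Gamma$. Let $A$ be a maximal connected split Cartan subgroup, with restricted root spaces $\mathfrak g_\beta$.

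**Theorem B.** *Suppose $G$ has no compact factors and $\Gamma$ is irreducible. Let $\mu$ be an ergodic $A$-invariant probability measure on $X$ projecting to Haar measure on $G/\Gamma$. Let $\mathfrak h$ be the Lie algebra of the stabilizer of $\mu$ in $G$. For a restricted root $\beta$, let $E_\beta$ be the fiberwise Oseledets space with Lyapunov functional exactly $\beta$ (zero if there is none). Then*
$$\dim E_\beta\ \ge\ \dim\mathfrak g_\beta-\dim(\mathfrak g_\beta\cap\mathfrak h).$$

Earlier results concern the sum of the Oseledets spaces of all functionals positively proportional to $\beta$. When $\mathfrak g_\beta\not\subset\mathfrak h$, this sum has dimension at least 1 by Brown, Rodriguez Hertz and Wang [BRW1]. The bound is raised to 2 in [ABZ] for higher-dimensional root spaces and measures invariant under a minimal parabolic subgroup.

### Method

As in [KS, BRW1, ABZ], we use an element of $\ker\beta$. It acts isometrically on $\mathfrak g_\beta$. The difficulty is that it may distort the fiber directions without bound.

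We pass to a flag bundle, which splits the fiber directions into one-dimensional coordinates. Proposition 3.5 then shows that if one such coordinate determines a coordinate of $\mathfrak g_\beta$, the two are proportional. So each fiber dimension accounts for at most one dimension of $\mathfrak g_\beta$.

Section 3 is pure ergodic theory. Section 4 proves Theorem B, and Section 5 deduces Theorem A.

## 2. Setting and quoted results

Until the reduction in Section 5, $G$ has no compact factors and $\Gamma$ is irreducible. Logarithms are to base 2. Roots and Lyapunov functionals are homomorphisms $A\to\mathbb R$, normalized so that $\mathrm{Ad}(a)=2^{\beta(a)}$ on $\mathfrak g_\beta$. For every root $\beta$,

$$\text{the spaces }\mathfrak g_\sigma\text{ with }\sigma\notin\mathbb R\beta\text{ generate }\mathfrak g. \tag{2.1}$$

Indeed, their sum is normalized by the remaining weight spaces, so they generate an ideal. This ideal meets every simple factor, by the rank assumption.

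Write $\gamma p$ for $\alpha(\gamma)p$, and write points of $X$ as $[g,p]=[g\gamma^{-1},\gamma p]$. Let $\pi:X\to G/\Gamma$ be the projection. Let $\mathcal M$ be the compact convex set of probability measures on $X$ projecting to Haar measure.

Let $\ell(g)$ be the distance from $g$ to the identity in a right-invariant Riemannian metric. Fix a Borel fundamental domain $\mathcal D\subset G$ on which all powers of $\ell$ are integrable [BRW1, §2]. We measure vectors tangent to the fibers using $X\cong\mathcal D\times M$. By [LMR] and the chain rule,

$$|\gamma|\le C\ell(\gamma)+C,\qquad \|\alpha(\gamma)\|_{C^{1+\kappa}}\le 2^{C|\gamma|+C}. \tag{2.2}$$

Hence Oseledets' theorem [BRW2, Theorem 2.4] applies to every ergodic $A$-invariant $\mu\in\mathcal M$. It gives an equivariant splitting $\ker D\pi=\bigoplus_\lambda E_\lambda$, indexed by the fiberwise Lyapunov functionals.

Besides standard ergodic theory, we use the following four results.

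**(Q1)** If $\alpha$ does not have uniform subexponential growth of derivatives, then some ergodic $A$-invariant $\mu\in\mathcal M$ has a nonzero fiberwise Lyapunov functional. See [BFH3, Theorem D], or [BFH1, §§5–6] for cocompact $\Gamma$.

**(Q2)** Uniform subexponential growth of derivatives implies the other conclusions of Theorem A, whether or not $\Gamma$ is irreducible. See [BFH1, Theorem 2.4 and §2.3], with strong property (T) from [dlS]. For regularity below $C^2$, see [ABZ, §3.1].

**(Q3)** If $\mu\in\mathcal M$ is $G$-invariant and $\dim M<n(G)$, then all its fiberwise exponents vanish. This is a consequence of cocycle superrigidity [Zi, FM]; see [ABZ, §3.1].

**(Q4)** Let $\mu\in\mathcal M$ be $A$-invariant, and let $a\in A$ act ergodically. Let $W(x)$ be the unstable manifold of $x$, consisting of the points whose backward $a$-orbits approach that of $x$ exponentially. Then $h_\mu(a)<\infty$. Moreover, on a conull set there is a measurable partition $\xi$ such that, with $\xi_n=a^{-n}\xi$, each $\xi_{n+1}$ refines $\xi_n$ and
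$$\bigcap_{n\in\mathbb Z}\xi_n(x)=\{x\},\qquad \bigcup_{n\in\mathbb Z}\xi_n(x)=W(x),\qquad H(\xi_1\mid\xi)=h_\mu(a).$$
This is due to Ledrappier–Strelcyn and Ledrappier–Young [LS, LY]. The $C^{1+\kappa}$ and noncompact versions are in [Br] and [BRW2, Part 2]. Their hypotheses are verified for $X$ in [BRW1, §2].

## 3. Rigidity of one-dimensional coordinates

### 3.1. Conventions

Let $(\Omega,\nu)$ be a standard probability space. Let $T,S$ be commuting invertible measure-preserving maps generating an ergodic $\mathbb Z^2$-action. We freely replace $\Omega$ by an invariant conull Borel subset. We identify measurable partitions and random variables with the $\sigma$-algebras they generate.

We use two elementary facts repeatedly.

**Tails.** Let $\zeta_n$ be measurable partitions with $\zeta_n(x)\subset\zeta_{n+1}(x)$. A function is measurable mod 0 for every $\zeta_n$ if and only if it has a measurable version constant on each set $\bigcup_n\zeta_n(x)$. To obtain this version, take the upper limit of $\zeta_n$-measurable versions.

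**Fano's inequality.** Say that a $\sigma$-algebra $\mathcal A$ *confines* a random variable $P$ to $K$ values on an event $E$ if, on $E$, the value of $P$ lies in an $\mathcal A$-measurable set of cardinality at most $K$. If $P$ takes at most $2^t$ values in all, then
$$H(P\mid\mathcal A)\le1+\log K+t\,\mathbb P(E^c).$$

For $z\in\mathbb R$ and $s\ge0$, let $[z]_s$ be the word formed by the first $\lfloor s\rfloor$ binary digits of the fractional part of $z$.

### 3.2. Leaf systems and coordinates

A **leaf system** consists of a Borel equivalence relation $\mathcal R$ on $\Omega$, invariant under $T\times T$ and $S\times S$, and a measurable partition $\xi$. With $\xi_n=T^{-n}\xi$, we require:

- **(L1)** $\xi_{n+1}$ refines $\xi_n$, $\ \bigcap_n\xi_n(x)=\{x\}$, and $\bigcup_n\xi_n(x)=\mathcal R(x)$.
- **(L2)** The entropy $h=H(\xi_1\mid\xi)$ is finite.
- **(L3)** Every $S$-invariant measurable function is $\xi$-measurable mod 0.

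If $f$ is $S$-invariant, so is each $f\circ T^n$. Thus (L1) and (L3) show that $f$ is constant on $\mathcal R$-classes after a null set is discarded.

A **coordinate of exponent** $\lambda>0$ is a Borel function $y:\mathcal R\to\mathbb R$, together with positive multiplicative Borel cocycles $\rho$ on $\mathcal R$ and $\tau$ on $\mathbb Z^2\times\Omega$, such that

$$\begin{gathered}y(x,x'')=y(x,x')+\rho(x,x')\,y(x',x''),\\ y(gx,gx')=\tau_g(x)\,y(x,x'),\qquad \rho(gx,gx')=\frac{\tau_g(x)}{\tau_g(x')}\,\rho(x,x')\quad(g\in\mathbb Z^2),\end{gathered} \tag{3.1}$$

and $\frac1n\log\tau_{T^n}\to\lambda$ almost everywhere as $n\to\pm\infty$.

The coordinate is **flat** if $\rho=1$, $\tau_S=1$ and $\tau_T=2^\lambda$. It is **trivial** if it vanishes after a null set is discarded. Its kernel $\ker y=\{y=0\}$ is again a leaf system, with atoms $\xi(x)\cap(\ker y)(x)$.

For a positive measurable function $\theta$, the *rescaling* $\theta(x)y(x,x')$ again satisfies (3.1). Its cocycles are $\theta(x)\rho(x,x')/\theta(x')$ and $\tau_g\cdot(\theta\circ g)/\theta$. Taking
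$$\log\theta=\sup_{n\in\mathbb Z}\big(\log\tau_{T^n}-\lambda n-\lambda|n|/2\big),$$
we can arrange that $\lambda/2\le\log\tau_T\le2\lambda$, without changing the exponent. We then call $y$ **normalized**.

Choose a measurable selector $x\mapsto x^*\in\xi(x)$, constant on atoms, and put
$$Y(x)=y(x^*,x),\qquad R(x)=\rho(x^*,x).$$
For a coordinate called $u$ we write $U$ in place of $Y$. The partition of $\ker y$ is $\xi\vee Y$. For $g\in\mathbb Z^2$,

$$Y=Y_g+r_g\cdot(Y\circ g),\qquad r_g=\frac{R}{\tau_g\cdot(R\circ g)}, \tag{3.2}$$

where **both $Y_g$ and $r_g$ are $\xi\vee g^{-1}\xi$-measurable**. Indeed, with $x^g=g^{-1}((gx)^*)$, the identities (3.1) give $Y_g(x)=y(x^*,x^g)$ and $r_g(x)=\rho(x^*,x^g)/\tau_g(x^g)$.

### 3.3. Entropy of digits

The first lemma is a form of the Ledrappier–Young formula; compare [LY, FH].

**Lemma 3.1.** *Let $y_1,\dots,y_k$ be coordinates with exponents $\lambda_i$. Put $\mathbf Y=(Y_i)_i$ and $D_n=([Y_i]_{\lambda_in})_i$. Then*
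$$\lim_{n\to\infty}\tfrac1nH(D_n\mid\xi)=\delta(y_1,\dots,y_k):=h-H(\xi_1\mid\xi\vee\mathbf Y).$$
*In particular, passing to the kernel of a coordinate of exponent $\lambda$ lowers the entropy by at most $\lambda$.*

*Proof.* Write $\delta$ for the right side. For a coordinate of exponent $\lambda$, (3.2) shows that $\frac1j\log r_{T^j}\to-\lambda$ in probability. Hence, for each $\varepsilon>0$, the partition $\xi_n$ confines $D_n$ to $2^{\varepsilon n}$ values with probability tending to 1. So $H(D_n\mid\xi_n)=o(n)$.

The chain rule for mutual information gives
$$H(D_n\mid\xi)-H(D_n\mid\xi_n)=\sum_{j=0}^{n-1}\big(h-H(\xi_{j+1}\mid\xi_j\vee D_n)\big).$$
Each term lies in $[0,\delta]$, because $\xi_j\vee\mathbf Y=T^{-j}(\xi\vee\mathbf Y)$.

Suppose $\varepsilon n\le j\le(1-\varepsilon)n$. With probability tending to 1, uniformly in $j$, the partition $\xi_j$ determines $Y_i$ to within $1/4$. Then $\xi_j\vee D_n$ determines $Y_i$ to within $2^{1-\lambda_in}$. By (3.2), it determines $\mathbf Y\circ T^j$ up to an error tending to zero in probability, uniformly in $j$.

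Whenever $\mathbf Y^{(l)}\to\mathbf Y$ in probability, we have
$$\limsup_lH(\xi_1\mid\xi\vee\mathbf Y^{(l)})\le H(\xi_1\mid\xi\vee\mathbf Y).$$
To see this, use (L2) to approximate $\mathbf Y$ by a finite partition of $\mathbb R^k$ whose boundary is null for the law of $\mathbf Y$. The terms with $\varepsilon n\le j\le(1-\varepsilon)n$ therefore tend uniformly to $\delta$. Let $\varepsilon\to0$. ∎

### 3.4. Cocycles invariant under $S$

The next lemma adapts an idea of Katok and Spatzier [KS]: isometric dynamics along leaves forces translation invariance.

**Lemma 3.2.** *Let $c:\mathcal R\to\mathbb R^k$ be an additive Borel cocycle with*
$$c(Sx,Sx')=c(x,x'),\qquad c(Tx,Tx')=L(x)\,c(x,x'),$$
*where $L:\Omega\to\mathrm{GL}_k(\mathbb R)$ is $S$-invariant. Put $L_n(x)=L(T^{n-1}x)\cdots L(x)$, and assume $\|L_n^{-1}\|\to0$ in probability.*

*(a) Up to null sets, there is a smallest measurable family of subspaces $V(x)$, constant on classes, with $c(x,x')\in V(x)$. Its dimension is constant. We call it the rank of $c$.*

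*(b) Suppose the rank is $k$. Put $Z(x)=c(x^*,x)$. Let $z$ be independent of $x$ and uniform in $B=[0,1)\times[0,\eta)^{k-1}$, where $\eta>0$. Then for every $t>0$,*
$$H\big([z_1]_t\mid\xi\vee(L_nZ-z)\big)\longrightarrow\lfloor t\rfloor\qquad(n\to\infty).$$

*Proof.* (a) We may assume that $L$ is constant on classes. Let $V_n(x)$ be the span of the essential range of $c(x',x'')$, where $x',x''$ are independent and distributed by the conditional measure on $\xi_n(x)$. Almost everywhere,
$$V_{n+1}(x)\subset V_n(x),\qquad V_n(Tx)=L(x)V_{n+1}(x).$$
The dimensions of the $V_n$ thus have the same distribution. So all the $V_n$, $n\in\mathbb Z$, agree almost everywhere with one family $V$.

By (L1), after discarding a null set, $V$ is constant on classes and contains the values of $c$. Any other such family contains $V_0=V$. Applying this to $V\circ S$ shows that $V$ is $S$-invariant. Hence $\dim V$ is invariant under $T$ and $S$, and is constant.

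(b) On $\Omega\times B$, declare $(x,z)\sim(x',z')$ if $(x,x')\in\mathcal R$ and $z'=z+c(x,x')$. Let $\mathcal G_n$ be the partition obtained by also requiring $x'\in\xi_{-n}(x)$. Its pullback under $T^n\times\mathrm{id}$ is $\xi\vee(L_nZ-z)$. The $\sigma$-algebras $\mathcal G_n$ decrease to the $\sigma$-algebra $\mathcal G$ of $\sim$-saturated sets.

Fix a Borel set $D\subset B$ and put $f=\mathbb P(z\in D\mid\mathcal G)$. By reverse martingale convergence, it suffices to show that $f=|D|/|B|$.

The map $S\times\mathrm{id}$ preserves $\sim$ and $z$, so it preserves $f$. Thus $x\mapsto f(x,\cdot)\in L^1(B)$ is $S$-invariant, and we may assume it is constant on $\mathcal R$-classes. Since $f$ is also $\sim$-invariant, for each $(x,x')\in\mathcal R$ we get
$$f(x,z)=f(x,z+c(x,x'))$$
for almost every $z$ such that both arguments lie in $B$.

For almost every $x$, the vectors $c(x,x')$ include arbitrarily short bases of $\mathbb R^k$. Indeed, the essential range of $c(x,\cdot)$ on $\xi(x)$ contains a basis in an open ball of some finite measurable radius $r(x)$. Applying this at $T^nx$ gives a basis at $x$ of length at most $\|L_n(x)^{-1}\|\,r(T^nx)$. This tends to zero in probability, hence almost everywhere along a subsequence.

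A bounded function on a box with arbitrarily short bases of local periods is almost everywhere constant. To see this, mollify it. Then approximate the segment between two interior points by a path whose steps are plus or minus the vectors of a short basis.

So $f$ depends only on $x$ and is independent of $z$. Therefore $f=\mathbb P(z\in D\mid f)=|D|/|B|$. ∎

**Corollary 3.3.** *If $u$ is a nontrivial flat coordinate of exponent $\beta$, then $H([U]_{\beta m}\mid\xi)=\beta m-o(m)$.*

*Proof.* The cocycle $u$ has rank 1. Put $w=2^{\beta n}U-z$, with $z$ uniform in $[0,1)$. Then $w$ confines $[U]_{\beta n}$ to $O(1)$ values. Also $w$ and $[U]_{\beta(n+m)}$ together confine $[z]_{\beta m}$ to $O(1)$ values. The constants are absolute. By Lemma 3.2(b),
$$\liminf_nH\big([U]_{\beta(n+m)}\mid\xi\vee[U]_{\beta n}\big)\ge\beta m-O(1).$$
Summing over $n=0,m,2m,\dots$ gives $\delta(u)\ge\beta-O(1/m)$. Hence $\delta(u)=\beta$, and Lemma 3.1 gives the claim. ∎

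### 3.5. Predicting one coordinate from another

Suppose $Y$ determines $U$ on atoms of $\xi$. We show that new digits of $U$ can be predicted from the earlier ones and from *any* sufficiently accurate approximation to $Y$. The predictor need not know how much accuracy is sufficient.

**Lemma 3.4.** *Let $u$ be a flat coordinate of exponent $\beta$, and $y$ a normalized coordinate of exponent $\lambda$. Suppose $u$ vanishes on $\ker y$. Put $s_n=\log\tau_{T^n}$, where $\tau$ belongs to $y$.*

*Given $\varepsilon>0$ and $C\ge1$, for every sufficiently large $m$ there are infinitely many $n$ with the following property. On any extension of the probability space, let $\mathcal A\supset\xi$ be a $\sigma$-algebra, and let $\hat U$, $\hat Y$ and $\hat r>0$ be $\mathcal A$-measurable. Put*
$$E=\big\{|U-\hat U|\le C2^{-\beta n},\quad |Y-\hat Y|\le\hat r\le2^{-s_{n+m}}\big\}.$$
*Then*
$$H\big([2^{\beta n}(U-\hat U)]_{\beta m}\mid\mathcal A\big)\le\mathbb P(E^c)\,\beta m+\varepsilon m.$$

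*Proof.* Write $\mathsf U_n=[U]_{\beta n}$ and $\mathsf Y_n=[Y]_{s_n}$. The latter is a word of random length. Since $U$ is $\xi\vee Y$-measurable, $\delta:=\delta(y)=\delta(u,y)$.

*Step 1. Uniformly in $n\ge0$,*
$$H(\mathsf Y_{n+m}\mid\xi\vee\mathsf U_n\vee\mathsf Y_n)\ge\delta m-o(m). \tag{3.3}$$

Fix $\eta>0$. Let $E_1$ be the event on which $s_m\circ T^n\ge(\lambda-\eta)m$ and all of
$$R^{\pm1},\qquad R^{\pm1}\circ T^n,\qquad |Y|\circ T^n,\qquad |U|\circ T^n$$
are at most $K$. For a suitable $K=K(\eta)$ and all large $m$, we have $\nu(E_1)\ge1-\eta$ for every $n$.

Put $Q=(\mathsf U_n,\mathsf Y_n)$ and $P=[Y\circ T^n]_{\lambda m}$. By (3.2), on $E_1$ the partition $\xi_n$ determines $s_n$ to within $2\log K$. It also determines $Y$ to within $K^32^{-s_n}$ and $U$ to within $K2^{-\beta n}$. So it confines $Q$ to $O_K(1)$ values.

Since $s_{n+m}=s_n+s_m\circ T^n$, the same formula shows that $\xi_n\vee\mathsf Y_{n+m}$ confines $P$ to $O_K(2^{\eta m})$ values on $E_1$.

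Let $H_1$ denote entropy for $\nu$ conditioned on $E_1$. Then
$$\begin{aligned}H(P\mid\xi_n)&\le1+\eta\lambda m+\nu(E_1)\big(H_1(Q\mid\xi_n)+H_1(\mathsf Y_{n+m}\mid\xi\vee Q)+H_1(P\mid\xi_n\vee\mathsf Y_{n+m})\big)\\&\le H(\mathsf Y_{n+m}\mid\xi\vee Q)+\eta(\lambda+1)m+O_K(1).\end{aligned}$$
The left side is $H([Y]_{\lambda m}\mid\xi)=\delta m+o(m)$. Since $\eta$ is arbitrary, (3.3) follows.

*Step 2. The new digits of $U$ carry little information.* For deterministic $n$ and $s$, define
$$\Phi(n,s)(x)=-\log\nu^\xi_x\big\{x':\mathsf U_n(x')=\mathsf U_n(x),\ [Y(x')]_s=[Y(x)]_s\big\},$$
where $\nu_x^\xi$ is the conditional measure on $\xi(x)$. This is nondecreasing in $n$ and $s$. The notation $\Phi(n,s_k)$ means the function $x\mapsto\Phi(n,s_k(x))(x)$. We claim that

$$\mathbb E\,\Phi(n,s_n)\le\delta n+o(n). \tag{3.4}$$

Where $s_n\le(\lambda+\eta)n$, bound $\Phi(n,s_n)$ by $\Phi(n,(\lambda+\eta)n)$. Its mean is at most $(\delta+\eta)n+o(n)$, by Lemma 3.1. The remaining event has probability tending to zero. On it, use the bound $\Phi(n,2\lambda n)$, which exceeds $(\beta+2\lambda)n+t$ with probability at most $2^{-t}$. This proves (3.4).

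Next fix an atom of $\xi$ and values $\mathsf u,\mathsf y$ of $\mathsf U_n,\mathsf Y_n$. To each word $\mathsf y'$ extending $\mathsf y$ by at most $2\lambda m+1$ digits, assign the weight
$$q(\mathsf y')=\frac{\nu^\xi_x\{\mathsf U_n=\mathsf u,\ [Y]_{|\mathsf y'|}=\mathsf y'\}}{\nu^\xi_x\{\mathsf U_n=\mathsf u,\ [Y]_{|\mathsf y|}=\mathsf y\}}.$$
The weights of the words of each length sum to 1, so the total weight is at most $2\lambda m+2$. Moreover $-\log q(\mathsf Y_{n+m})=\Phi(n,s_{n+m})-\Phi(n,s_n)$. Gibbs' inequality and (3.3) give, uniformly in $n$,

$$\mathbb E\big[\Phi(n,s_{n+m})-\Phi(n,s_n)\big]\ge\delta m-o(m). \tag{3.5}$$

Now telescope $\Phi(n,s_n)$ along $n=0,m,2m,\dots$, increasing the second argument first at each step. Comparing (3.4) with (3.5) yields

$$\liminf_{n\to\infty}\mathbb E\big[\Phi(n+m,s_{n+m})-\Phi(n,s_{n+m})\big]=o(m). \tag{3.6}$$

*Step 3. Short lists at all finer scales.* Fix a small $\eta>0$ and a large $m$. Take any of the infinitely many $n$ for which the expectation in (3.6) is at most $\eta^2m$. For a word $w$ and an integer $s\ge0$, put
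$$p_s(w)=\nu\big(\mathsf U_{n+m}=w\mid\xi\vee\mathsf U_n\vee[Y]_s\big),\qquad \Lambda_s=\Big\{w:\max_{t\le s}p_t(w)\ge2^{-\eta m}\Big\}.$$
The integrand in (3.6) is $-\log p_{\lfloor s_{n+m}\rfloor}(\mathsf U_{n+m})$. By Markov's inequality, $\mathsf U_{n+m}\in\Lambda_{\lfloor s_{n+m}\rfloor}$ with probability at least $1-\eta$.

Each $p_s(w)$ is a martingale in $s$. Doob's maximal inequality gives
$$\mathbb E\,\Big|\bigcup_s\Lambda_s\Big|\le\sum_w2^{\eta m}\,\nu(\mathsf U_{n+m}=w)=2^{\eta m}.$$
So, for large $m$, there is an event $E_2$ of probability at least $1-2\eta$ on which
$$\mathsf U_{n+m}\in\Lambda_s\quad\text{and}\quad|\Lambda_s|\le2^{2\eta m}\qquad\text{for all }s\ge\lfloor s_{n+m}\rfloor.$$

*Step 4. Conclusion.* Put $\hat s=\lfloor-\log\hat r\rfloor$. On $E$ we have $\hat s\ge\lfloor s_{n+m}\rfloor$, and $\mathcal A$ confines $(\mathsf U_n,[Y]_{\hat s})$ to $O_C(1)$ values.

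The set $\Lambda_s$ is a function of the $\xi$-atom and the words $\mathsf U_n,[Y]_s$. Hence $\mathcal A$ provides $O_C(1)$ candidates for $\Lambda_{\hat s}$. Take the union of those of size at most $2^{2\eta m}$. On $E\cap E_2$ this union contains $\mathsf U_{n+m}$.

It follows that $\mathcal A$ confines $[2^{\beta n}(U-\hat U)]_{\beta m}$ to $O_C(2^{2\eta m})$ values on $E\cap E_2$. Fano's inequality proves the lemma if $\eta$ is small enough. ∎

### 3.6. The rigidity statement

**Proposition 3.5.** *Let $u$ be a nontrivial flat coordinate of exponent $\beta$, and let $y$ be any coordinate, of exponent $\lambda$. Suppose $u$ is trivial on $\ker y$. Then $\lambda=\beta$, and $y$ is trivial on $\ker u$.*

*Proof.* Discard a null set so that $u$ vanishes on $\ker y$, and normalize $y$.

*Step 1. The functions $\log\tau_{S^j}$, $j\in\mathbb Z$, form a tight family.* Suppose not. The functions $\log\tau_{S^{-j}}$ and $-\log\tau_{S^j}$ have the same law. So there is $p>0$ such that, for every $t$, some $j$ satisfies $\nu(\tau_{S^j}\ge t)\ge p$.

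Choose $C\ge1$ so that each of $|U|,|Y|,R,1/R$ exceeds $C$ with probability less than $p/8$. Take $\varepsilon=p\beta/4$ and $m$ large. Choose $j$ with
$$\nu\big(\tau_{S^j}\ge C^32^{2\lambda m}\big)\ge p.$$
For $n$ as in Lemma 3.4, put $g=S^jT^n$ and, in the notation of (3.2),
$$\mathcal A=\xi\vee g^{-1}\xi,\qquad \hat U=U_g,\qquad \hat Y=Y_g,\qquad \hat r=Cr_g.$$
Then $2^{\beta n}(U-\hat U)=U\circ g$.

With probability at least $p/2$, the functions $|U|\circ g$, $|Y|\circ g$, $R$ and $1/(R\circ g)$ are at most $C$, and $\tau_{S^j}\circ T^n\ge C^32^{2\lambda m}$. On this event,
$$|Y-\hat Y|\le\hat r\le C^3/\tau_g\le2^{-s_n-2\lambda m}\le2^{-s_{n+m}}.$$
Lemma 3.4 and invariance of $\nu$ give, for infinitely many $n$,
$$H\big([U]_{\beta m}\mid\xi\vee S^j\xi_{-n}\big)\le(1-p/4)\beta m.$$
As $n\to\infty$, the atoms of $\xi\vee S^j\xi_{-n}$ increase to those of $\xi$, by (L1) and the $S$-invariance of $\mathcal R$. So the left side tends to $H([U]_{\beta m}\mid\xi)$. For large $m$ this contradicts Corollary 3.3.

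*Step 2. A rescaling of $y$ is additive and $S$-invariant.* A tight real cocycle is a coboundary [Sc]. Here is the argument, which does not need ergodicity. By tightness and averaging, the map $(x,t)\mapsto(Sx,t+\log\tau_S(x))$ has an invariant probability measure over $\nu$. The least median $t(x)$ of its fiber measures satisfies $t(Sx)=t(x)+\log\tau_S(x)$.

Rescale $y$ by $\theta=2^{-t}$, and mark the resulting objects with a tilde. Then $\tilde\tau_S=1$. By the cocycle identity, each $\tilde\tau_{T^n}$ is $S$-invariant, so we may assume it is constant on classes.

Put $\psi=\log\tilde R$. By (3.2), $\psi-\psi\circ T^n$ is $\xi_n$-measurable for $n\ge0$. Let $d_n$ denote distance to the $\xi_n$-measurable functions in the metric $\mathbb E\min(1,|f-f'|)$. By (L1),
$$d_0(\psi)=d_n(\psi\circ T^n)=d_n(\psi)\longrightarrow0.$$
Thus $\tilde R$ is $\xi$-measurable mod 0. After discarding a null set, $\tilde\rho(x,x')=\tilde R(x')/\tilde R(x)=1$ whenever $x'\in\xi(x)$. Since $\tilde\rho$ is $T\times T$-invariant, $\tilde\rho=1$ on $\mathcal R$. Choose the selector anew in the remaining conull set.

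Lemma 3.2 now applies to $c=(u,\tilde y)$, with $L=\mathrm{diag}(2^\beta,\tilde\tau_T)$.

*Step 3. The rank of $c$ is not 2.* Suppose it is. Take $C=1$, $\varepsilon=\beta/4$ and $m$ large in Lemma 3.4. In Lemma 3.2(b) we have $Z=(U,\theta(x^*)Y)$. Put $w=L_nZ-z$ and
$$\mathcal A=\xi\vee w,\qquad \hat U=2^{-\beta n}w_1,\qquad \hat Y=\frac{w_2}{\theta(x^*)\tilde\tau_{T^n}},\qquad \hat r=\frac{\eta}{\theta(x^*)\tilde\tau_{T^n}}.$$
Then $2^{\beta n}(U-\hat U)=z_1$ and $|Y-\hat Y|\le\hat r$. Also
$$\hat r\,2^{s_{n+m}}\le\eta\,2^{2\lambda m}\,\frac{\theta(x)}{\theta(x^*)\,\theta(T^nx)}.$$
The last fraction is tight in $n$. So we can choose $\eta$, depending on $m$ but not on $n$, such that $\mathbb P(E)\ge1/2$. Lemma 3.4 gives $H([z_1]_{\beta m}\mid\mathcal A)\le3\beta m/4$ for infinitely many $n$. This contradicts Lemma 3.2(b).

*Step 4. Conclusion.* The cocycle $u$ is nontrivial, and hence so is $\tilde y$. Each has rank 1. By minimality in Lemma 3.2(a), the space $V(x)$ of $c$ projects onto both axes. It is therefore a line with finite nonzero slope, and
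$$y(x,x')=\varphi(x)\,u(x,x')$$
for a measurable, nowhere zero function $\varphi$. So $y$ vanishes on $\ker u$. Comparing the transformation rules gives $\tau_{T^n}=2^{\beta n}(\varphi\circ T^n)/\varphi$, whence $\lambda=\beta$. ∎

## 4. Proof of Theorem B

Fix $\mu$ and a root $\beta$. Choose $b\in\ker\beta$ with $\sigma(b)\neq0$ for every root $\sigma\notin\mathbb R\beta$. By (2.1) and the Mautner phenomenon, $b$ acts ergodically on $G/\Gamma$. Then choose $a\in A$ such that:

- $\beta(a)>0$, and $\sigma(a)$ has the sign of $\sigma(b)$ for every root $\sigma\notin\mathbb R\beta$;
- distinct functionals among the roots and the fiberwise Lyapunov functionals take distinct values at $a$;
- $a$ acts ergodically on $(X,\mu)$.

The first condition defines a nonempty open set. The others exclude only countably many hyperplanes [PS].

Let $N$ be the connected group with Lie algebra $\mathfrak n=\bigoplus_{\sigma(a)>0}\mathfrak g_\sigma$. Let $E^t_x$ be the fiberwise Oseledets space of $a$ with exponent $t$, taken to be zero if $t$ is not an exponent. Thus $E^{\beta(a)}=E_\beta$.

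### 4.1. Affine coordinates along unstable manifolds

Call a sequence $(\gamma_k)_{k\ge0}$ in $\Gamma$ *adapted to $g\in G$* if $\ell(a^{-k}g\gamma_k^{-1})=o(k)$. For almost every $g$, the ergodic theorem shows that the sequence defined by $a^{-k}g\gamma_k^{-1}\in\mathcal D$ is adapted. By (2.2), any two adapted sequences satisfy

$$|\gamma_k|=O(k),\qquad |\gamma_{k+1}\gamma_k^{-1}|=o(k),\qquad |\gamma_k'\gamma_k^{-1}|=o(k). \tag{4.1}$$

A sequence adapted to $g$ is adapted to every element of $ANg$.

We work on an $\langle a,b\rangle$-invariant conull set of points $x=[g,p]$ that are Oseledets regular and admit adapted sequences. We identify the fiber tangent space at $x$ with $T_pM$. Then $|D_p\gamma_kw|=2^{-tk+o(k)}|w|$ uniformly for $w\in E^t_x$. The projections of the splitting $\bigoplus_tD_p\gamma_kE^t_x$ have norm $2^{o(k)}$. We may also assume that $g\Gamma$ has trivial stabilizer in $N$, by recurrence of its backward orbit.

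Embed $M$ smoothly in a Euclidean space. For a sequence of vectors $v=(v_k)$, define its decay rate
$$\chi(v)=-\limsup_k\tfrac1k\log|v_k|.$$
In this notation, $x'\in W(x)$ means that $x'=[\mathsf ng,p']$ for some $\mathsf n\in N$, and that
$$\Delta_k:=\gamma_kp'-\gamma_kp\quad\text{satisfies}\quad\chi(\Delta)>0.$$
The element $\mathsf n=\mathsf n(x,x')$ is unique. We regard $W$ as an equivalence relation.

The following is a version of nonstationary linearization.

**Lemma 4.1.** *Let $(x,x')\in W$ and $t>0$.*

*(a) If $\chi(\Delta)\ge t$, there is a unique $\mathbf y^t(x,x')\in E^t_x$ with*
$$\chi\big(\Delta_k-D_p\gamma_k\,\mathbf y^t(x,x')\big)>t.$$

*(b) For $w'\in E^t_{x'}$, there is a unique $\Theta^t(x,x')w'\in E^t_x$ with*
$$\chi\big(D_{p'}\gamma_k\,w'-D_p\gamma_k\,\Theta^t(x,x')w'\big)>t.$$

*These objects are Borel and do not depend on the adapted sequence or on the representative of $x$.*

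*Proof.* Uniqueness holds because a nonzero vector of $E^t_x$ has decay rate exactly $t$.

Let $\Pi_q$ be the orthogonal projection onto $T_qM$. For a $C^{1+\kappa}$ map $f:M\to M$ and $w\in T_{q'}M$,

$$\begin{aligned}|f(q')-f(q)-D_qf\,\Pi_q(q'-q)|&\le C\|f\|_{C^{1+\kappa}}|q'-q|^{1+\kappa},\\ |D_{q'}f\,w-D_qf\,\Pi_qw|&\le C\|f\|_{C^{1+\kappa}}|q'-q|^\kappa|w|.\end{aligned} \tag{4.2}$$

Let $v_k$ be the projection to $T_{\gamma_kp}M$ of $\Delta_k$ in case (a), and of $D_{p'}\gamma_kw'$ in case (b). By (4.2) for the identity map, projecting changes the sequence by one of decay rate greater than $t$.

Put $f_k=\gamma_{k+1}\gamma_k^{-1}$, whose $C^{1+\kappa}$ norm is at most $2^{o(k)}$. By (4.2),
$$\chi(v)\ge t,\qquad \chi(v_{k+1}-Df_k\,v_k)\ge t'$$
for some $t'>t$. Decrease $t'$ so that $(t,t']$ contains no exponent.

Write $v_k=\sum_sD_p\gamma_kw_k^s$ with $w_k^s\in E^s_x$. Then
$$\chi(w^s_k)\ge t-s,\qquad \chi(w^s_{k+1}-w^s_k)\ge t'-s.$$
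If $s>t'$, summing the increments gives $\chi(w^s_k)\ge t'-s$. If $s\le t$, then $w^s_k$ converges to a limit $w^s$, with $\chi(w_k^s-w^s)\ge t'-s$. This limit is zero when $s<t$. Therefore $\chi(v_k-D_p\gamma_kw^t)\ge t'$, which proves existence and measurability.

Independence of the adapted sequence follows by applying (4.2) to $\gamma'_k\gamma_k^{-1}$. Changing the representative of $x$ only multiplies all the $\gamma_k$ on the right by a fixed element. ∎

By uniqueness, $\Theta^t$ is a cocycle of linear isomorphisms on $W$. On the subrelation $\{\chi(\Delta)\ge t\}$,

$$\mathbf y^t(x,x'')=\mathbf y^t(x,x')+\Theta^t(x,x')\,\mathbf y^t(x',x''). \tag{4.3}$$

For $s\in\langle a,b\rangle$ we have $sx=[sg,p]$, and the same adapted sequence serves for $g$ and $sg$. Hence

$$\mathbf y^t(sx,sx')=D_xs\;\mathbf y^t(x,x'),\qquad \Theta^t(sx,sx')=D_xs\;\Theta^t(x,x')\,(D_{x'}s)^{-1}. \tag{4.4}$$

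Finally, $\mathbf y^t(x,x')=0$ exactly when $\chi(\Delta)>t$. So on $W$ the number $\chi(\Delta)$ is either a positive fiberwise exponent or $+\infty$. It equals $+\infty$ only when $p'=p$, because $|\Delta_k|\ge2^{-O(k)}|p'-p|$ by (4.1).

### 4.2. The flag extension

Let $\Omega\to X$ be the bundle whose fiber over $x$ consists of the following data: for each positive exponent $t$, a complete flag
$$E^t_x=F^t_0\supset F^t_1\supset\dots\supset F^t_{\dim E^t}=0$$
with an orientation of each successive quotient. Measurable orthonormal frames identify $\Omega$ with $X\times\mathsf F$, where $\mathsf F$ is a compact manifold. The derivatives of $a$ and $b$ give commuting maps $T$ and $S$ of $\Omega$.

Lift $W$ to $\Omega$ by declaring $(x,F)$ and $(x',F')$ equivalent if $(x,x')\in W$ and $F=\Theta(x,x')F'$. Call this relation $\widehat W$. It is invariant by (4.4). Lift the atoms of the partition $\xi$ of (Q4) to the $\widehat W$-classes. This gives a measurable partition $\hat\xi$ satisfying (L1).

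**Lemma 4.2.** *There is an ergodic $\langle T,S\rangle$-invariant probability measure $\nu$ on $\Omega$, projecting to $\mu$, such that*
$$H_\nu(\hat\xi_1\mid\hat\xi)=h_\nu(T)<\infty.$$

*Proof.* The measurable families $(\nu_x)$ of probability measures on the fibers form a weak-$*$ compact convex subset of $L^1(\mu;C(\mathsf F))^*$. Let $\mathcal K_n$ consist of the families for which, off a null set,
$$\nu_x=\Theta(x,x')_*\nu_{x'}\qquad\text{whenever }x'\in\xi_{-n}(x).$$
After transport to a selected point of each atom, this condition says that the family is $\xi_{-n}$-measurable. So the $\mathcal K_n$ are nonempty, compact, convex and decreasing.

Their intersection consists of the families invariant under $\Theta$ along $W$, and is preserved by $T$ and $S$. By the Markov–Kakutani theorem it contains common fixed points. Choose an extreme point of the set of these fixed points, and put $\nu=\int\nu_x\,d\mu(x)$.

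To see that $\nu$ is ergodic, let $B$ be an invariant set. The distance from $1_B$ to $L^2(\hat\xi_n)$ is independent of $n$ and tends to zero. So $B$ is, mod 0, a union of $\widehat W$-classes. Also $\nu_x(B)$ is constant, by ergodicity of $\mu$. If $0<\nu(B)<1$, conditioning on $B$ and on its complement contradicts extremality.

By $\Theta$-invariance, the conditional measures on atoms of $\hat\xi$ are the lifts of those on atoms of $\xi$. Thus $H_\nu(\hat\xi_1\mid\hat\xi)=h_\mu(a)$. It remains to show that $T$ has zero entropy relative to $X$.

On each $E^t$, the ratio of the largest to the smallest singular value of $Da^j$ is $2^{o(j)}$. So the fiber maps of $T^j$ have Lipschitz constant $2^{o(j)}$ almost everywhere. Let $\mathcal Q$ be a finite partition of $\mathsf F$ whose boundary is null for the marginal of $\nu$.

Given $x$, specifying the flag to precision $2^{-\varepsilon n}$ costs $O(\varepsilon n)$ bits. It determines the flags at all times $0\le j<n$ up to errors tending to zero in probability, uniformly in $j$. Hence
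$$H\Big(\bigvee_{j=0}^{n-1}T^{-j}\mathcal Q\ \Big|\ X\Big)\le O(\varepsilon n)+o(n).$$
The relative entropy is zero, and the Abramov–Rokhlin formula gives $h_\nu(T)=h_\mu(a)$. ∎

### 4.3. An array of leaf systems

Let $\mathcal E$ be the partition of $(\Omega,\nu)$ into $S$-ergodic components. Let $\mathcal R$ consist of the pairs in $\widehat W$ lying in the same component. Then $(\mathcal R,\hat\xi\vee\mathcal E)$ is a leaf system.

**Fiber coordinates.** List the pairs $(t,q)$, with $t$ a positive exponent and $1\le q\le\dim E^t$, in increasing lexicographic order. Let $d$ be their number. If the $i$th pair is $(t,q)$, let $\mathcal R_{i-1}\subset\mathcal R$ be defined by
$$\chi(\Delta)\ge t,\qquad \mathbf y^t(x,x')\in F^t_{q-1}.$$
On $\mathcal R_{i-1}$, let $y_i$ be the image of $\mathbf y^t$ in the line $F^t_{q-1}/F^t_q$. We identify this line with $\mathbb R$ using its orientation and norm.

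By (4.3) and (4.4), $y_i$ satisfies (3.1), with positive cocycles induced by $\Theta^t$ and by the derivative. Its exponent is $t$. We have $\mathcal R_0=\mathcal R$ and $\ker y_i=\mathcal R_i$, where $\mathcal R_d\subset\mathcal R$ is defined by $x'=\mathsf n(x,x')\,x$.

**Group coordinates.** Choose a basis $e_1,\dots,e_J$ of $\mathfrak n$ with $e_j\in\mathfrak g_{\sigma_j}$ and $\sigma_j(a)$ nondecreasing. Arrange that it contains a basis of $\mathfrak g_\beta\cap\mathfrak h$. Put
$$J_\beta=\{j:\sigma_j=\beta,\ e_j\notin\mathfrak h\},\qquad\text{so that}\qquad |J_\beta|=\dim\mathfrak g_\beta-\dim(\mathfrak g_\beta\cap\mathfrak h).$$
The groups $N_j=\exp\operatorname{span}(e_{j+1},\dots,e_J)$ are normal in $N$. The $e_j$-coefficient of $\exp^{-1}\mathsf n$ defines a homomorphism $u_j:N_{j-1}\to\mathbb R$ with kernel $N_j$.

For $0\le i\le d$ and $0\le j\le J$, put
$$\mathcal R_{i,j}=\mathcal R_i\cap\{\mathsf n\in N_j\}.$$
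These are obtained from $\mathcal R$ by taking successive kernels, so they are leaf systems. Specifically:

- $y_i$ is a coordinate on $\mathcal R_{i-1,j}$ with kernel $\mathcal R_{i,j}$.
- $u_j(\mathsf n)$ is a coordinate on $\mathcal R_{i,j-1}$ with kernel $\mathcal R_{i,j}$ and exponent $\sigma_j(a)$. It is flat when $\sigma_j=\beta$, because $\beta(b)=0$.

**Lemma 4.3.** *Every $u_j$ is nontrivial on $\mathcal R_{0,j-1}$.*

*Proof.* Let $\mathcal C$ be a $T$-invariant $\sigma$-algebra, and let $h(\mathcal C)$ be the entropy of $T$ on this factor. We first show that

$$H(\hat\xi_1\mid\hat\xi\vee\mathcal C)=h_\nu(T)-h(\mathcal C). \tag{4.5}$$

Since $H(\hat\xi_1\mid\hat\xi)<\infty$, there is a countable partition $\mathcal P$ of finite entropy with $\hat\xi_1=\hat\xi\vee\mathcal P$. (Number the pieces of each atom in order of decreasing conditional mass.) The partition $\hat\xi$ refines $\bigvee_{k\ge1}T^k\mathcal P$. So the left side of (4.5) is at most the entropy of $T$ relative to $\mathcal C$, which is the right side.

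Conversely, let $\mathcal Q\subset\mathcal C$ be a finite partition, and put $\mathcal Q^n=\bigvee_{k=0}^{n-1}T^{-k}\mathcal Q$. With $I$ denoting mutual information,
$$n\,I(\hat\xi_1;\mathcal Q\mid\hat\xi)\le\sum_{k=0}^{n-1}I(\hat\xi_{k+1};\mathcal Q^n\mid\hat\xi_k)\le H(\mathcal Q^n).$$
Hence $I(\hat\xi_1;\mathcal C\mid\hat\xi)\le h(\mathcal C)$. Together with Lemma 4.2, this proves (4.5).

Let $\mathcal B$ be the $\sigma$-algebra of the factor $G/\Gamma$. It is independent of $\mathcal E$, because $b$ is ergodic on $G/\Gamma$. So $h(\mathcal E\vee\mathcal B)=h(\mathcal E)+h(\mathcal B)$.

The partitions of $\mathcal R_{0,0}$ and $\mathcal R_{0,J}$ are $\hat\xi\vee\mathcal E$ and $\hat\xi\vee\mathcal E\vee\mathcal B$. By (4.5) and the formula for the entropy of Haar measure [MT, §9], the entropies of these two leaf systems differ by
$$h(\mathcal B)=\sum_{j=1}^J\sigma_j(a).$$
By Lemma 3.1, the step from $\mathcal R_{0,j-1}$ to $\mathcal R_{0,j}$ lowers the entropy by at most $\sigma_j(a)$. So it lowers the entropy by exactly $\sigma_j(a)>0$, and $u_j$ is nontrivial. ∎

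**Lemma 4.4.** *If $j\in J_\beta$, then $u_j$ is trivial on $\mathcal R_{d,j-1}$.*

*Proof.* Write $N=N^0\ltimes N'$, where $N^0$ corresponds to the roots positively proportional to $\beta$, and $N'$ to the roots with $\sigma(b)>0$. Then $b$ centralizes $N^0$, and conjugation by $b^{-1}$ contracts $N'$.

For almost every $x$, let
$$\mu_x=\lim_{K\to\infty}\frac1K\sum_{k=0}^{K-1}\delta_{b^{-k}x}$$
be its $b$-ergodic component. Let $Z_x$ be the stabilizer of $\mu_x$ in $N^0$. It is a closed subgroup, and $Z_{ax}=aZ_xa^{-1}$. We claim that $Z_x\subset\exp(\mathfrak h\cap\operatorname{Lie}N^0)$ almost everywhere.

The map $\mathrm{Ad}(a)$ is diagonalizable with positive eigenvalues, so its only recurrent points on a Grassmannian are fixed points. By Poincaré recurrence and ergodicity of $a$, the Lie algebra of $Z_x$ is therefore almost everywhere a fixed subalgebra $\mathfrak z$. Since $\mu=\int\mu_x\,d\mu(x)$, we have $\mathfrak z\subset\mathfrak h$.

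Choose a norm for which the root spaces are orthogonal, and consider
$$\inf\{|\exp^{-1}z|:z\in Z_x\smallsetminus\exp\mathfrak z\}\in(0,\infty].$$
Replacing $x$ by $ax$ multiplies this quantity by at least $2^{\beta(a)/2}$. By recurrence it is infinite almost everywhere. So $Z_x=\exp\mathfrak z$, proving the claim.

After discarding a null set, the $S$-ergodic component of each $(x,F)$ projects to $\mu_x$. A pair in $\mathcal R_d$ then satisfies $x'=\mathsf nx$ and $\mu_{x'}=\mu_x$. Write $\mathsf n=\mathsf n^0\mathsf n'$ with $\mathsf n^0\in N^0$ and $\mathsf n'\in N'$. Since
$$b^{-k}x'=\mathsf n^0\,(b^{-k}\mathsf n'b^k)\,b^{-k}x,$$
we have $\mu_{x'}=\mathsf n^0_*\mu_x$. Hence $\mathsf n^0\in Z_x$.

The algebra $\mathfrak h$ is $\mathrm{Ad}(A)$-invariant, so the $\mathfrak g_\beta$-component of $\exp^{-1}\mathsf n^0$ lies in $\mathfrak h$. This is also the $\mathfrak g_\beta$-component of $\exp^{-1}\mathsf n$. Its $e_j$-coefficient vanishes for $j\in J_\beta$. ∎

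### 4.4. The count

For $j\in J_\beta$, let $i(j)$ be the least $i$ such that $u_j$ is trivial on $\mathcal R_{i,j-1}$. By Lemmas 4.3 and 4.4, $1\le i(j)\le d$.

Put $i=i(j)$. On $\mathcal R_{i-1,j-1}$, the flat coordinate $u_j$ is nontrivial, and it is trivial on the kernel of $y_i$. Proposition 3.5 shows that $y_i$ has exponent $\beta(a)$ and is trivial on $\mathcal R_{i-1,j}$.

If $j'\in J_\beta$ and $j'>j$, then $y_i$ is also trivial on the subrelation $\mathcal R_{i-1,j'-1}$. So $\mathcal R_{i-1,j'-1}$ and $\mathcal R_{i,j'-1}$ agree off a null set, and $i(j')\ne i$.

Thus $j\mapsto i(j)$ injects $J_\beta$ into the set of indices of fiber coordinates of exponent $\beta(a)$. There are exactly $\dim E_\beta$ such indices. This proves Theorem B. ∎

## 5. Proof of Theorem A

We first reduce to the setting of Section 2. After lifting to a finite cover, $G$ is a direct product of almost simple groups. Write $G=K\times G'$, with $K$ compact and $G'$ without compact factors. By Selberg's lemma, a finite-index subgroup of $\Gamma$ has torsion-free projection to $K$. It then meets $K$ trivially and is isomorphic to a lattice in $G'$. A further finite-index subgroup is a product of irreducible lattices $\Gamma_i<G_i$, and $v(G_i)\ge v(G)$.

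All the conclusions pass from a finite-index subgroup to $\Gamma$; for the metric, average over cosets. Uniform subexponential growth passes from the $\Gamma_i$ to their product. By (Q2), it therefore suffices to prove uniform subexponential growth when $G$ has no compact factors and $\Gamma$ is irreducible.

Fix a system of positive roots, with unipotent group $N^+$ and Lie algebra $\mathfrak n^+$. Let $\mathfrak a$ be the Lie algebra of $A$, and $\mathfrak g_0$ its centralizer. The following reduction is due to [ABZ]. We include a proof.

**Lemma 5.1.** *If some ergodic $A$-invariant measure in $\mathcal M$ has a nonzero fiberwise Lyapunov functional, then there is such a measure that is also $N^+$-invariant.*

*Proof.* For $s\in A$ and an $s$-invariant $\mu\in\mathcal M$, the mean top fiberwise exponent is
$$\lambda_+(s,\mu)=\inf_{n\ge1}\frac1n\int\log\|Ds^n|_{\ker D\pi}\|\,d\mu.$$
Each integrand is continuous on fibers and dominated by an integrable function on $G/\Gamma$. Since the projection of $\mu$ is fixed, each integral is continuous in $\mu$. So $\lambda_+(s,\cdot)$ is upper semicontinuous.

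It is also unchanged by translating $\mu$ by an element of the centralizer of $s$, or by averaging such translates. Consequently, taking a limit of Følner averages over an abelian subgroup of that centralizer does not decrease it.

Choose connected normal subgroups $1=V_0\subset\dots\subset V_l=N^+$ of $N^+$, each obtained from the previous one by adjoining one root vector. Suppose $\mu\in\mathcal M$ is $A$-ergodic and $AV_{j-1}$-invariant, and has a nonzero functional. Let $e\in\mathfrak g_\sigma$ be the next root vector.

If all the fiberwise functionals lie in $\mathbb R\sigma$, then Theorem B and (2.1) show that $\mu$ is $G$-invariant, and we are done.

Otherwise choose $s\in\ker\sigma$ with $\lambda_+(s,\mu)>0$. Average over $\exp(\mathbb Re)$ and then over $A$. This gives an $AV_j$-invariant $\mu'\in\mathcal M$ with $\lambda_+(s,\mu')>0$. Almost all its $A$-ergodic components are $V_j$-invariant, by the Mautner phenomenon. They lie in $\mathcal M$, since Haar measure is $A$-ergodic. Choose one with positive top exponent for $s$, and continue by induction. ∎

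**Lemma 5.2.** *If a proper subalgebra $\mathfrak h\subset\mathfrak g$ contains $\mathfrak a+\mathfrak n^+$, then*
$$\sum_{\beta<0}\big(\dim\mathfrak g_\beta-\dim(\mathfrak g_\beta\cap\mathfrak h)\big)\ge v(G).$$
*Also $n(G)>v(G)$.*

*Proof.* The algebra $\mathfrak h$ is the sum of its intersections with the weight spaces. Let $\beta<0$ and $0\ne e\in\mathfrak g_\beta\cap\mathfrak h$. By $\mathfrak{sl}_2$ theory, $(\operatorname{ad}e)^2:\mathfrak g_{-\beta}\to\mathfrak g_\beta$ is bijective. So $\mathfrak g_\beta\subset\mathfrak h$.

It follows that $\mathfrak g_0$ normalizes each $\mathfrak h\cap\mathfrak g_\beta$, so $\mathfrak h+\mathfrak g_0$ is a parabolic subalgebra. It is proper, because the root spaces generate $\mathfrak g$. Its codimension is the displayed sum.

In a nontrivial irreducible real representation of dimension $n$, the algebra $\mathfrak a+\mathfrak n^+$ preserves a line. The stabilizer of this line is proper and has codimension at most $n-1$. Hence $n-1\ge v(G)$. ∎

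Now suppose $\dim M\le v(G)$ and $\alpha$ does not have uniform subexponential growth of derivatives. By (Q1) and Lemma 5.1, there is an $A$-ergodic, $AN^+$-invariant $\mu\in\mathcal M$ with a nonzero fiberwise functional. Since $\dim M<n(G)$, (Q3) shows that $\mu$ is not $G$-invariant. Theorem B and Lemma 5.2 give
$$\dim M\ \ge\ \sum_{\beta<0}\dim E_\beta\ \ge\ \sum_{\beta<0}\big(\dim\mathfrak g_\beta-\dim(\mathfrak g_\beta\cap\mathfrak h)\big)\ \ge\ v(G).$$
This is impossible in case 1.

In case 2, equality holds throughout, so every fiberwise Lyapunov functional is a negative root. Their sum, with multiplicities, is then nonzero. But this sum vanishes when $\alpha$ preserves a smooth volume. This contradiction proves Theorem A. ∎
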